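\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\Mod}[1]{\ (\mathrm{mod}\ #1)}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\bh}{\boldsymbol{h}}
\newcommand{\bu}{\boldsymbol{u}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title[High moments of primes in progressions]{High moments of primes in progressions to almost all large moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

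\begin{abstract}
Without any form of the prime $k$-tuple conjecture, we show that for almost all large moduli $q$, the number of primes up to $N$ in a random reduced class modulo $q$ has Gaussian moments of every order up to $c\log\log N/\log\log\log N$. This range of orders is best possible up to a factor $O((\log\log\log N)^3)$. The main tool is an averaged Hardy--Littlewood estimate for $k$-tuples with a saving of $N^{-k^{-O(k)}}$.
\end{abstract}

\maketitle

\section{Introduction}

How evenly are the primes up to $N$ shared among the reduced classes modulo $q$? If $q$ is at most a power of $\log N$, then by the Siegel--Walfisz theorem
\[
\psi(N;q,a):=\sum_{\substack{n\leq N\\ n\equiv a\Mod q}}\Lambda(n)
\]
is close to $N/\varphi(q)$ in every such class. For $q$ near $N$, one asks instead for the statistics of the error as $a$ varies. Hooley predicted that its mean square is asymptotic to $N\log q/\varphi(q)$. This holds on average over large $q$ by work of Montgomery and Hooley, and Friedlander and Goldston \cite{FG96} obtained it conditionally for individual $q\geq N^{1/2+\epsilon}$. Hooley \cite{Hoo98} also treated the third moment on average over $q$. Under the generalized Riemann hypothesis, de la Bret\`eche and Fiorilli \cite{BF} gave lower bounds for weighted moments on average over $N$.

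We are concerned with the normalized moments
\[
M_K(N;q):=\frac1{\varphi(q)}\sideset{}{^*}\sum_{a\Mod q}\Bigg(\frac1{\sqrt{N\log q/\varphi(q)}}\sum_{\substack{n\leq N\\ n\equiv a\Mod q}}\Big(\Lambda(n)-\frac q{\varphi(q)}\Big)\Bigg)^K,
\]
which are to be compared with the moments $\mu_K$ of a standard Gaussian. Let
\[
\lambda:=\frac{N}{\varphi(q)\log N},
\]
which is about the mean number of primes in a class. For integers $0=h_1<\cdots<h_k$ with $h_kq<N$, put
\[
\mathcal E(q,\bh):=\max_{0\leq x\leq N-h_kq}\Bigg|\sum_{n\leq x}\prod_{i=1}^k\Lambda(n+h_iq)-\fS(q\bh)x\Bigg|,
\]
where $\fS(\mathcal D):=\prod_p(1-1/p)^{-k}(1-|\mathcal D\bmod p|/p)$ is the singular series. Following Montgomery and Soundararajan \cite{MS04}, Leung \cite[Theorem 1.1]{Leu} assumed a uniform prime $k$-tuple conjecture, in effect $\mathcal E(q,\bh)\ll_kN^{1-\delta}$. For fixed $K$ and $N^{1-2\delta/(K+3)}\leq\varphi(q)\leq N/\log N$, he deduced that
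\begin{equation}\label{eq:leung}
M_K(N;q)=\mu_K+O_{K,\delta}\Bigg(\lambda^{-\frac1{8K}}+\Big(\frac N{\varphi(q)}\Big)^{\frac K2+1}(\log N)^{\frac K2}N^{-\delta}+\frac{(\log_2N)^3}{\log N}\Bigg).
\end{equation}
Here $\log_j$ is the $j$-fold iterated logarithm. For primes in short intervals, moments of growing order and tails were studied by Kuperberg \cite{Kup} and Jha \cite{Jha}, under prime $k$-tuple conjectures that are also uniform in $k$.

In this paper we let $K$ grow with $N$, nearly as fast as is possible, and we assume no conjecture. The price is a small set of exceptional moduli, and a shorter power range of $q$ than in \eqref{eq:leung}.

\begin{theorem}\label{thm:main}
There is an absolute constant $C>0$ with the following property. Let $K\geq2$ and $N$ be integers with $K^{CK}\leq\log N$, and put $\eta:=K^{-CK}$. Then all but at most $N^{1-2\eta}$ of the moduli $q$ with $q\geq N^{1-\eta}$ and $\varphi(q)\leq N/\log N$ satisfy
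\[
|M_K(N;q)-\mu_K|\leq K^{CK}\Big(\lambda^{-1/2}+\frac{(\log_2N)^3}{\log N}\Big).
\]
\end{theorem}

The term $\lambda^{-1/(8K)}$ of \eqref{eq:leung} has become $\lambda^{-1/2}$, which is the skewness of a Poisson variable of mean $\lambda$. The uniformity in $K$ also yields a rate in the Gaussian law.

\begin{corollary}\label{cor:main}
Given $0<\epsilon<1$, there is $c>0$ such that the following holds for large $N$. All but at most $N\exp(-2(\log N)^{1-\epsilon})$ of the moduli $q$ with
\[
(\log N)^{1+\epsilon}\leq N/q\leq\exp((\log N)^{1-\epsilon})
\]
satisfy
\[
M_K(N;q)=\mu_K+O((\log N)^{-\epsilon/4})\qquad\text{for every }K\leq c\,\frac{\log_2N}{\log_3N}.
\]
For these $q$, uniformly in $v\in\mathbb R$, the proportion of reduced classes $a\Mod q$ with $\psi(N;q,a)\leq N/\varphi(q)+v\sqrt{N\log q/\varphi(q)}$ is
\[
\frac1{\sqrt{2\pi}}\int_{-\infty}^ve^{-x^2/2}\,dx+O_\epsilon\Bigg(\sqrt{\frac{\log_3N}{\log_2N}}\Bigg).
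\]
\end{corollary}

Slightly higher moments are dominated by irregularities of the kind found by Maier \cite{Mai85} and by Friedlander and Granville \cite{FG89}.

\begin{theorem}\label{thm:fail}
There is an absolute constant $C>0$ with the following property. Let $N$ be large and $H:=N/q$. Suppose that $3\log_2N\log_3N\leq\log H\leq(\log N)^{1/3}$, and that $q$ has at most $(\log_2N)^2$ distinct prime factors. Then
\[
M_K(N;q)\geq(\log N)^K\qquad\text{for every even }K\geq C\log H\log_2H.
\]
\end{theorem}

Almost all $q$ satisfy the condition on prime factors, and $\mu_K\leq K^{K/2}$. Taking $\log H\asymp\log_2N\log_3N$, we see that the moment asymptotic in Corollary \ref{cor:main} is false for some $K\asymp\log_2N(\log_3N)^2$. Its range of $K$ is therefore optimal up to a factor $O((\log_3N)^3)$.

The prime $k$-tuple conjecture is replaced by the following estimate.

\begin{theorem}\label{thm:HL}
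There is an absolute constant $C_0>0$ such that, if $k\geq2$ and $k^{C_0k}\leq\log N$, then for all integers $0=h_1<\cdots<h_k$ we have
\[
\sum_{q<N/h_k}\mathcal E(q,\bh)\leq N^{2-k^{-C_0k}}.
\]
\end{theorem}

For a fixed tuple $\bh$, qualitative estimates of this type come from the work of Green, Tao and Ziegler \cite{GT10,GTZ12}. Matthiesen, Ter\"av\"ainen and Wang \cite{MTW}, building on work of Leng, saved any power of $\log N$. What matters for us is that the exponent in Theorem \ref{thm:HL} is almost singly exponential in $k$, since this is what brings Theorem \ref{thm:main} close to Theorem \ref{thm:fail}.

Our one deep input is the recent theorem of OpenAI \cite{Ope26} (see also \cite{Liu26}) that no Dirichlet $L$-function vanishes in the half-plane $\Re s>7/8$. We use it only through the standard consequences
\begin{equation}\label{eq:PNT}
\sum_{\substack{n\leq x\\ n\equiv a\Mod r}}\mu(n)\ll x^{15/16},\qquad
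\psi(x;r,a)=1_{(a,r)=1}\frac x{\varphi(r)}+O(x^{15/16}),
\end{equation}
which hold uniformly in $x\geq1$, $r\geq1$ and $a$.

Sections \ref{sec:I}--\ref{sec:HL} prove Theorem \ref{thm:HL}, with no use of nilsequences or of the inverse theorem for the Gowers norms. We use dual functions and degree lowering in the spirit of Peluse and Prendiville \cite{Pel19,PP24}. The key point is that each step raises the relevant density only to a power $O(k)$. Lemma \ref{lem:major} is a quantitative relative of Jenvey's argument that strongly stationary processes have no irrational eigenvalues \cite{Jen97,FH18}, and the induction in Lemma \ref{lem:sparse} is modelled on one of Viola \cite{Vio09}. Sections \ref{sec:mart} and \ref{sec:main} compute the moments of a version of Granville's random model \cite{Gra95}. As in the work of Banks, Ford and Tao \cite{BFT23}, we treat the sieve as a martingale.

\medskip
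\noindent\textit{Notation.} Implied constants are absolute unless a subscript indicates otherwise. In particular they do not depend on $k$ or $K$. A starred sum runs over reduced classes, and $\E$ denotes an expectation or a uniform average. A function is \emph{bounded} if its modulus is at most $1$. We write $e(x)=e^{2\pi ix}$, $\|x\|$ for the distance to $\Z$, and $\|X\|_m$ for the $L^m$ norm of a random variable. The functions $\tau,\omega,\Omega$ have their usual meanings, and $c_d$ is Ramanujan's sum. Thus $1_{m\mid n}=m^{-1}\sum_{d\mid m}c_d(n)$, and $c_t(n)=t1_{t\mid n}-1$ for $t$ prime.

\section{Type I sums of split functions}\label{sec:I}

In this section and the next, $k$ and $N$ exceed a large absolute constant, all intervals have length at most $N$, and
\[
J:=2^{k-1},\qquad\kappa:=4^k,\qquad0<\epsilon\leq(\log N)^{-\kappa}.
\]
Each statement holds for every such $\epsilon$. A factor $1/\epsilon$ absorbs any quantity of size $O(2^Jk^2(\log N)^{100})$.

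Call a function $F$ on an abelian group \emph{split} if $F(z_1+\cdots+z_k)$ is a convex combination of products $b_1\cdots b_k$, where $b_i$ is a bounded function of $(z_1,\dots,z_k)$ that does not depend on $z_i$. Split functions are bounded, and bounded constants are split. The class is closed under conjugation, products, convex combinations and composition with affine maps.

\begin{lemma}\label{lem:CS}
Let $F$ be split on $\Z^m$, and let $\Psi$ be supported in a box $\mathcal B\subset\Z^m$. Choose $v_i^0,v_i^1\in\mathcal B$ independently and uniformly for $1\leq i<k$. For $\nu\in\{0,1\}^{k-1}$, put $v_\nu:=\sum_iv_i^{\nu_i}$, and let $\Psi_\nu$ be $\Psi$ or $\overline\Psi$ according as $\sum_i\nu_i$ is even or odd. Then
\[
|\E_{z\in\mathcal B}F(z)\Psi(z)|\leq k^m\Bigg(\E_v\Bigg|\frac1{|\mathcal B|}\sum_z\prod_\nu\Psi_\nu(z+v_\nu)\Bigg|\Bigg)^{1/J}.
\]
\end{lemma}

\begin{proof}
We have $\sum_zF(z)\Psi(z)=\sum_{z\in\mathcal B'}\E_{v_i\in\mathcal B}(F\Psi)(z+v_1+\cdots+v_{k-1})$ for a box $\mathcal B'$ with $|\mathcal B|\leq|\mathcal B'|\leq k^m|\mathcal B|$. By convexity we may replace $F$ by a product of $k$ bounded functions, each omitting one of the variables. Apply the Cauchy--Schwarz inequality $k-1$ times, as in \cite{BNS92}. The $i$-th application doubles $v_i$ and removes the factors that omit $v_i$. The surviving factors omit $z$, and are removed by taking the absolute value of the sum over $z$.
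\end{proof}

\begin{lemma}\label{lem:ram}
Let $F$ be split on $\Z$, and let $\mathcal B$ be an interval of $X$ integers. Put
\[
E(d):=\frac1{dX}\max_{n_0,I}\Bigg|\sum_{n\in I}c_d(n-n_0)F(n)\Bigg|,
\]
where $n_0\in\Z$ and $I$ runs over the subintervals of $\mathcal B$. Then for $R\geq1$,
\[
\sum_{R<d\leq X^{1/\kappa}}E(d)\ll k(\log X)^3R^{-1/\kappa}.
\]
\end{lemma}

\begin{proof}
We may assume that the sum is nonempty. Let $w:=\lfloor\log R/(2kJ)\rfloor$. The mean of $|c_d|$ is at most $2^{\omega(d)}$. Hence the terms with $\Omega(d)>w$ contribute
\[
\ll(2/3)^w\sum_{d\leq X}\frac{2^{\omega(d)}(3/2)^{\Omega(d)}}d\ll(2/3)^w(\log X)^3\ll R^{-1/\kappa}(\log X)^3.
\]
The other terms add up to $\E_{n\in\mathcal B}F(n)\Psi(n)$, where $\Psi(n)=\sum_d\varsigma_d1_{I_d}(n)c_d(n-n_d)/d$ with $|\varsigma_d|=1$. Apply Lemma \ref{lem:CS} and expand the product over tuples $(d_\nu)$.

Let $m\leq X^{J/\kappa}$ be the least common multiple of such a tuple. The inner sum is the sum of a bounded $m$-periodic function over an interval. After division by $X$, it is at most the modulus of the mean of this function, plus $m/X$. The terms $m/X$ total at most $X^{2J/\kappa-1}\leq1/R$.

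The mean vanishes unless each prime power $p^j$ exactly dividing $m$ divides at least two of the $d_\nu$. Modulo $m$, the joint law of the $v_i^0,v_i^1$ is at most $(1+m/X)^{2k}\leq2$ times the uniform law. For uniform residues, including that of $z$, any two of the $z+v_\nu$ are independent and uniform. Use the Chinese remainder theorem, and for each $p^j$ keep two factors $|c_{p^j}|/p^j$ and bound the others by $1$. The modulus of the mean then has expectation at most $2\cdot4^{\omega(m)}/m^2$.

Finally $\Omega(m)\leq wJ$, so $m$ has at most $\sum_{i\leq w}\binom{wJ}i\leq(eJ)^w$ divisors $d$ with $\Omega(d)\leq w$. Therefore
\[
|\E_{n\in\mathcal B}F(n)\Psi(n)|\leq k\Bigg(\frac1R+2(4eJ)^{wJ}\sum_{m>R}\frac1{m^2}\Bigg)^{1/J}\ll k(4eJ)^wR^{-1/J}.
\]
Since $4eJ\leq e^k$, this is $\ll kR^{-1/(2J)}$.
\end{proof}

Given an integer $T$, let $\E_t$ denote the average over the primes $t\in(T,2T]$. Suppose that $T\geq\epsilon^{-2\kappa}$, $X\geq(2T)^\kappa$ and $1\leq s\leq T$. Applying Lemma \ref{lem:ram} to the restriction of a split function $F$ to each residue class of modulus at most $s$, we get
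\begin{equation}\label{eq:primes}
\E_t\max_P\Bigg|\frac1X\sum_{n\in P}c_t(n)F(n)\Bigg|\leq s^2\epsilon,
\end{equation}
where $P$ runs over the progressions in $[1,X]$ of common difference at most $s$.

In the next result there is no restriction on the relative size of $A$ and $B$.

\begin{proposition}\label{prop:I}
Let $F$ be split on $\Z$ and let $\beta$ be bounded. Let $A\geq\epsilon^{-\kappa^5}$ and $B\geq1$, with $AB\leq N$. Suppose that some progression $P\subset[1,A]$ satisfies
\[
\Bigg|\sum_{a\in P}\sum_{b\leq B}\beta(b)F(ab)\Bigg|\geq\epsilon AB.
\]
Then $|\sum_{b\in P'}\beta(b)|\geq\epsilon^{\kappa^2}B$ for some progression $P'\subset[1,B]$.
\end{proposition}

\begin{proof}
Write $P=\{a\in I:a\equiv a_0\Mod r\}$, where $I\subset(0,A]$ is a real interval. As $|P|\geq\epsilon A$, we have $r\leq2/\epsilon$. The function
\[
\gamma(b):=\frac1A\sum_{a\in P}F(ab)=\sum_{d\mid rb}\frac1{rbA}\sum_{n\in bI}c_d(n-a_0b)F(n)
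\]
is split. Let $\gamma^\sharp$ be the part of the last sum with $d\leq R:=\epsilon^{-10\kappa}$. As $b\leq B$ runs through a class modulo $d$, the $d$-th term has supremum and total variation $O(d\log N)$. By partial summation, $\gamma^\sharp$ is therefore a linear combination on $[1,B]$ of indicators of progressions of difference at most $R$, with coefficients of total modulus at most $R^4$. So it suffices to prove that
\begin{equation}\label{eq:approx}
\mathcal N:=\Bigg(\frac1B\sum_{b\leq B}|\gamma(b)-\gamma^\sharp(b)|^2\Bigg)^{1/2}\leq2\epsilon^2.
\end{equation}
We keep $F$ and $r$ fixed and regard $\mathcal N$ as a function of $(A,B,I,a_0)$. Put $T:=\lceil R^{26\kappa}\rceil$.

Suppose first that $B\leq(2T)^\kappa$, so that $(rB)^\kappa\leq A/2$. Lemma \ref{lem:ram} for the interval $[1,AB]$ gives
\[
\frac1B\sum_{b\leq B}|\gamma(b)-\gamma^\sharp(b)|\leq\sum_{R<d\leq rB}E(d)\sum_{\substack{b\leq B\\ d\mid rb}}\frac d{rb}\ll k(\log N)^4\epsilon^{10}.
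\]
Also $|\gamma(b)-\gamma^\sharp(b)|\ll r^{-1}\sum_{d\mid rb}2^{\omega(d)}\ll\tau(b)^2$, so the mean of $|\gamma-\gamma^\sharp|^3$ is $O((\log N)^{63})$. By the Cauchy--Schwarz inequality, $\mathcal N\leq\epsilon^2$.

Now suppose that $B>(2T)^\kappa$. For a prime $t\in(T,2T]$, let $\gamma_t,\gamma_t^\sharp,\mathcal N_t$ correspond to the data $(tA,B/t,tI,ta_0)$. Since $t>R>r$, we have $\gamma^\sharp(tb)=\gamma_t^\sharp(b)$ and
\[
\gamma(tb)-\gamma_t(b)=\frac1{tA}\sum_{\substack{a\in tI\\ a\equiv ta_0\Mod r}}c_t(a)F(ab).
\]
We use \eqref{eq:primes} twice, with $R^{-13}$ in place of $\epsilon$. First, it gives $\E_t|\gamma(tb)-\gamma_t(b)|\leq1/R$ for every $b$. Second, on expanding the square and using the description of $\gamma^\sharp$ above, it gives
\[
\E_t\Bigg|\frac tB\sum_{b\leq B/t}|\gamma(tb)-\gamma^\sharp(tb)|^2-\mathcal N^2\Bigg|
=\E_t\Bigg|\frac1B\sum_{b\leq B}c_t(b)|\gamma(b)-\gamma^\sharp(b)|^2\Bigg|\ll R^{8+4-13}.
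\]
Hence $\mathcal N\leq\mathcal N_t+O(R^{-1/2})$ for some $t$. After at most $\log N$ such steps we reach the first case, and \eqref{eq:approx} follows.
\end{proof}

\section{Type II sums of dual functions}\label{sec:II}

Let $G$ denote a finite abelian group, and let $w_i\in G$. By a \emph{dual function} we mean a function on $\Z$ of the form
\[
D(n)=\E_{x\in G}\prod_{i=1}^kg_i(x+nw_i),\qquad g_i\text{ split on }G.
\]
By a \emph{$j$-fold correlation} we mean a function on $\Z^2$ of the form
\[
F(t,y)=\E_{x\in G}\prod_{i=1}^jg_i(t,x+yw_i),\qquad g_i\text{ split on }\Z\times G.
\]
Functions of both kinds are split. For integers $a,b$, the function $D(at+by)$ is a $k$-fold correlation. The $j$-fold correlations are closed under conjugation, under the substitutions $y\mapsto y+ut$ with $u\in\Z$, and under products (take the product of the groups).

Our goal is the following estimate.

\begin{proposition}\label{prop:II}
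Let $D$ be a dual function and let $\alpha,\beta$ be bounded. Let $A,B\geq\epsilon^{-k^{2k}}$ be integers with $AB\leq N$. If
\[
\Bigg|\sum_{a\leq A}\sum_{b\leq B}\alpha(a)\beta(b)D(ab)\Bigg|\geq\epsilon AB,
\]
then $|\sum_{a\in P}\alpha(a)|\geq\epsilon^{k^{2k}}A$ for some progression $P\subset[1,A]$.
\end{proposition}

We begin with two lemmas in which the prime $t$ is both a modulus and an argument of $F$.

\begin{lemma}\label{lem:dense}
Let $T\geq\epsilon^{-\kappa}$ and $Y\geq T^\kappa$ be integers, let $\theta\in\mathbb R$, and let $F$ be split on $\Z^2$. For each prime $t\in(T,2T]$, let $I_t\subset[1,Y]$ be an interval, and let $\phi_t$ be a bounded function on $\Z$ with $\phi_t(y+t)=e(\theta)\phi_t(y)$. Assume that either
\begin{enumerate}
\item[(a)] $\theta=0$ and every $\phi_t$ has mean zero, or
\item[(b)] $\|m\theta\|\geq T^\kappa/Y$ for all integers $1\leq m\leq T^\kappa$.
\end{enumerate}
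Then $\E_t|Y^{-1}\sum_{y\in I_t}\phi_t(y)F(t,y)|\leq\epsilon$.
\end{lemma}

\begin{proof}
Multiplying each $\phi_t$ by a unimodular constant, we may drop the absolute values. Apply Lemma \ref{lem:CS} on $(T,2T]\times[1,Y]$ with $\Psi(t,y)=1_{t\text{ prime}}1_{I_t}(y)\phi_t(y)$. Outside an event of probability at most $J^2/T$, the first coordinates of the $v_\nu$ are distinct. In that case fix the first coordinate of $z$. What remains is the sum over an interval of a product $\Theta(y)$ of translates of $J$ functions $\phi_{t_\nu}$ or $\overline{\phi_{t_\nu}}$, where the primes $t_\nu$ are distinct. Let $\Pi\leq(2T)^J$ be their product.

In case (a), $\Theta$ has period $\Pi$ and mean zero, so the sum is at most $\Pi$ in modulus. In case (b), $\Theta(y+\Pi)=e(m\theta)\Theta(y)$ with $m=\sum_\nu\pm\Pi/t_\nu$. No $t_\nu$ divides $m$, so $0<|m|\leq T^\kappa$. Summing a geometric series in each class modulo $\Pi$ gives the bound $\Pi Y/T^\kappa$. Both bounds are at most $Y/T$. Hence the average in question is $\ll k^2(\log T)((J^2+1)/T)^{1/J}$, which suffices.
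\end{proof}

\begin{lemma}\label{lem:sparse}
Let $T\geq\epsilon^{-\kappa^2}$ and $Y\geq T^\kappa$ be integers. For every $k$-fold correlation $F$ and all intervals $I_t\subset[1,Y]$,
\[
\E_t\Bigg|\frac1Y\sum_{y\in I_t}c_t(y)F(t,y)\Bigg|\leq\epsilon.
\]
\end{lemma}

\begin{proof}
Let $s_j$ be the supremum of the left side over all $j$-fold correlations and all choices of intervals. A $1$-fold correlation does not depend on $y$, so $s_1\leq2T/Y\leq\epsilon^\kappa$.

Let $F$ be a $j$-fold correlation with $j\geq2$. Translating $x$, we may assume that $w_j=0$. Put $\Gamma_x(t,y):=\prod_{i<j}g_i(t,x+yw_i)$. By the Cauchy--Schwarz inequality, the square of the left side is at most
\[
\E_t\E_x\frac1{Y^2}\sum_{y,y'\in I_t}c_t(y)c_t(y')\Gamma_x(t,y)\overline{\Gamma_x(t,y')}.
\]
We insert the identity
\[
c_t(y)c_t(y')=t1_{t\mid y'-y}\,c_t(y)-c_t(y)-c_t(y')+c_t(y'-y).
\]
For fixed integers $u,h$, the function $\E_x\Gamma_x(t,y)\overline{\Gamma_x(t,y+ut+h)}$ is a $(j-1)$-fold correlation. Writing $y'=y+ut$ with $|u|\leq Y/T$, we see that the first term contributes at most $6s_{j-1}$. Writing $y'=y+h$ with $|h|<Y$, we see that the second contributes at most $2s_{j-1}$. By symmetry, so does the third.

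For fixed $x$, the last term gives $Y^{-1}\sum_{y\in I_t}\Gamma_x(t,y)\phi_t(y)$, where
\[
\phi_t(y):=\frac1Y\sum_{y'\in I_t}c_t(y'-y)\overline{\Gamma_x(t,y')}
\]
has period $t$, mean zero, and modulus at most $3$. Since $\Gamma_x$ is split on $\Z^2$, Lemma \ref{lem:dense}(a) bounds this contribution by $3\epsilon^\kappa$.

Thus $s_j^2\leq10s_{j-1}+3\epsilon^\kappa$. By induction $s_j\leq13\epsilon^{\kappa/2^{j-1}}$, and so $s_k\leq\epsilon$.
\end{proof}

For the rest of this section, $A,B$ are positive integers with $AB\leq N$, $D$ is a dual function, $\beta_0$ is split on $\Z$, and
\begin{equation}\label{eq:gamma}
\gamma(a):=\frac1B\sum_{b\leq B}\beta_0(b)D(ab)\qquad(a\in\Z).
\end{equation}
We show that products of translates of $\gamma$ have only major arc frequencies, along any progression whatsoever.

\begin{lemma}\label{lem:major}
Put $M:=\epsilon^{-\kappa^4}$, and suppose that $B\geq M$. Let $r\in\Z$, and let $g(\ell)$ be a product of at most $J$ factors $\gamma(a_j+r\ell)$ or $\overline{\gamma(a_j+r\ell)}$, with $a_j\in\Z$. Let $L\leq A$ be a positive integer. If
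\[
\Bigg|\sum_{\ell\in I}g(\ell)e(\theta\ell)\Bigg|\geq\epsilon L
\]
for some interval $I\subset[1,L]$, then $\|m\theta\|\leq M/L$ for some integer $1\leq m\leq M$.
\end{lemma}

\begin{proof}
We may assume that $L\geq M$. Let $T:=\lceil\epsilon^{-5\kappa^2}\rceil$, so that $(2T)^\kappa\leq M$, and put
\[
\gamma_t(a):=\frac tB\sum_{b\leq B/t}\beta_0(tb)D(atb).
\]
The function $b\mapsto\beta_0(b)D(ab)$ is split, so \eqref{eq:primes} gives $\E_t|\gamma(a)-\gamma_t(a)|\leq\epsilon^3$ for every $a$. On average over $t$, we may thus replace $\gamma$ by $\gamma_t$ in $g$, at a cost of $J\epsilon^3L\leq\epsilon L/2$. Expand the product and use the triangle inequality. We find integers $b_j\leq B/T$, independent of $t$, such that
\[
\E_t\Bigg|\frac1L\sum_{\ell\in I}e(\theta\ell)F(t,t\ell)\Bigg|\geq2^{-J-1}\epsilon\geq\epsilon^2.
\]
Here $F(t,y)$ is the product of the functions $D(a_jb_jt+rb_jy)$ or their conjugates, so it is a $k$-fold correlation.

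Let $Y:=2TL$ and $I_t:=[t\min I,t\max I]$. Squaring gives
\[
\epsilon^4\leq\E_t\frac1{L^2}\sum_{|u|<L}e(-\theta u)\sum_{y,\,y+ut\in I_t}\frac{1+c_t(y)}tF(t,y)\overline{F(t,y+ut)}.
\]
By Lemma \ref{lem:sparse}, applied for each $u$, the part containing $c_t(y)$ is at most $4\epsilon^5$. The other part equals $\E_t(tL)^{-1}\sum_{y\in I_t}F(t,y)\phi_t(y)$, where
\[
\phi_t(y):=\frac1L\sum_{\substack{u\in\Z\\ y+ut\in I_t}}e(-\theta u)\overline{F(t,y+ut)}
\]
is bounded and satisfies $\phi_t(y+t)=e(\theta)\phi_t(y)$. If condition (b) of Lemma \ref{lem:dense} held, this part would be at most $2\epsilon^5$, a contradiction. So (b) fails, and the lemma follows.
\end{proof}

Let $g$ be bounded and supported in $[1,A]$. Put $\Delta_ug(x):=g(x+u)\overline{g(x)}$ and $\widehat g(\xi):=\sum_xg(x)e(-x\xi)$. Let $\sigma_g$ be the measure $A^{-1}|\widehat g(\xi)|^2d\xi$ on $\mathbb R/\Z$, which has mass at most $1$. Let $\fM(r,W)$ be the set of points within $W/A$ of $r^{-1}\Z$. We call $g$ \emph{$\epsilon$-rational} if
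\[
\sigma_g(\fM(r,R))\geq\epsilon\quad\text{for some positive integer }r\leq R,\qquad\text{where }R:=\epsilon^{-\kappa^5}.
\]
This property becomes weaker as $\epsilon$ decreases. It is important that only one denominator $r$ is involved.

We shall also use the following implication. If $W\geq1$ and $L:=\lfloor A/(100rW)\rfloor\geq1$, then
\begin{equation}\label{eq:local}
\sigma_g(\zeta+\fM(r,4W))\geq\epsilon\quad\Longrightarrow\quad\max_x\Bigg|\sum_{\ell\leq L}g(x+r\ell)e(-r\zeta\ell)\Bigg|\geq\epsilon L.
\end{equation}
Indeed, $|\sum_{\ell\leq L}e(r\ell(\xi-\zeta))|\geq L/2$ for $\xi$ in the set on the left. By Parseval's identity, the squared moduli of the sums on the right therefore total at least $\epsilon AL^2/4$, and at most $2A$ of them are nonzero.

Write $\gamma_0:=\gamma1_{[1,A]}$, and $\Delta_{\bu}:=\Delta_{u_1}\cdots\Delta_{u_j}$ for $\bu\in\Z^j$.

\begin{lemma}\label{lem:lower}
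Suppose that $A,B\geq\epsilon^{-\kappa^6}$. Let $g=\Delta_{\bu}\gamma_0$, where $\bu\in\Z^j$ and $0\leq j\leq k-2$. If $\Delta_ug$ is $\epsilon$-rational for at least $\epsilon A$ integers $u$, then $g$ is $\epsilon^{101k}$-rational.
\end{lemma}

\begin{proof}
Let $\mathcal U\subset(-A,A)$ be the set of these $u$, and let $r_u\leq R:=\epsilon^{-\kappa^5}$ be the corresponding denominators. Define $\phi_u$ by
\[
\widehat{\phi_u}(\xi)=\widehat{\Delta_ug}(\xi)\max\Big\{0,\,1-\frac A{2R}\operatorname{dist}(\xi,r_u^{-1}\Z)\Big\}.
\]
The multiplier is the Fourier transform of a probability measure on $\Z$, namely a Fej\'er kernel. So $\phi_u$ is bounded and $\sum_x|\phi_u(x)|^2\leq A$. Moreover $\sum_x\Delta_ug(x)\overline{\phi_u(x)}\geq\epsilon A/2$. Summing over $u$ and applying the Cauchy--Schwarz inequality in $x$, we get
\[
\sum_{u,u'\in\mathcal U}\sum_xg(x+u)\overline{g(x+u')}\,\overline{\phi_u(x)}\phi_{u'}(x)\geq\epsilon^4A^3/4.
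\]
The Fourier transform of $\phi_u\overline{\phi_{u'}}$ is supported in $\fM(r_ur_{u'},4R)$. Hence the inner sum has modulus at most $A\,\sigma_{\Delta_{u-u'}g}(\fM(r_ur_{u'},4R))^{1/2}$, and so
\begin{equation}\label{eq:pairs}
\sum_{u,u'\in\mathcal U}\sigma_{\Delta_{u-u'}g}(\fM(r_ur_{u'},4R))\geq\epsilon^8A^2/64.
\end{equation}

Each $\xi$ lies within $4R/A$ of at most one fraction with denominator at most $R^2$. When this fraction exists, let $d(\xi)$ be its reduced denominator. Let $\mathcal P_h$ be the set of $\xi$ such that $d(\xi)\mid r_ur_{u'}$ for at least $\epsilon^9A$ pairs $u,u'\in\mathcal U$ with $u-u'=h$. There are at most $2A$ pairs for each $h$, and $\Delta_hg=0$ unless $|h|<A$. So \eqref{eq:pairs} gives
\begin{equation}\label{eq:popular}
\sum_h\sigma_{\Delta_hg}(\mathcal P_h)\geq\epsilon^9A.
\end{equation}

We now find a common denominator by random sampling. Let $\xi\in\mathcal P_h$, and let $d$ be any divisor of $d(\xi)$. For each of the pairs above, one of $(d,r_u)$ and $(d,r_{u'})$ is at least $\sqrt d$. Hence a uniformly random $v\in\mathcal U$ has $(d,r_v)\geq\sqrt d$ with probability at least $\epsilon^9/4\geq\epsilon^{10}$.

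Put $n:=10k+1$ and choose $v_1,\dots,v_n\in\mathcal U$ independently. Let $d_0:=d(\xi)$ and $d_i:=d_{i-1}/(d_{i-1},r_{v_i})$. With probability at least $\epsilon^{10n}$ we have $d_i\leq\sqrt{d_{i-1}}$ for all $i$, and then $d_n\leq R^{2/2^n}=1/\epsilon$. Choose also a uniformly random positive integer $r_*\leq1/\epsilon$, and put $r:=r_*r_{v_1}\cdots r_{v_n}\leq R^{n+1}$. Then $d(\xi)\mid r$ with probability at least $\epsilon^{10n+1}$. The law of $r$ does not depend on $h$ or $\xi$. By \eqref{eq:popular}, some $r\leq R^{n+1}$ therefore satisfies
\[
\sum_h\sigma_{\Delta_hg}(\fM(r,4R))\geq\epsilon^{10n+10}A\geq\epsilon'A,\qquad\epsilon':=\epsilon^{101k}.
\]

Since $\sum_h|\widehat{\Delta_hg}(\xi)|^2=\int|\widehat g(\zeta)|^2|\widehat g(\zeta+\xi)|^2d\zeta$, the left side equals
\[
A\int\sigma_g(\zeta+\fM(r,4R))\,d\sigma_g(\zeta).
\]
So $\sigma_g(\zeta+\fM(r,4R))\geq\epsilon'$ for some $\zeta$. Apply \eqref{eq:local} with $W=R$, and then Lemma \ref{lem:major}, both with $\epsilon'$ in place of $\epsilon$. This is legitimate because $g(x+r\ell)$ is a product of the required form multiplied by the indicator of an interval. As $(\epsilon')^{-\kappa^4}\leq R$, we obtain $m\leq R$ with $\|mr\zeta\|\leq R/L\leq200rR^2/A$. Thus
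\[
\zeta+\fM(r,4R)\subset\fM(mr,204R^2).
\]
Both $mr$ and $204R^2$ are at most $R^{101k}=(\epsilon')^{-\kappa^5}$, so $g$ is $\epsilon'$-rational.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:II}]
In \eqref{eq:gamma}, take the split function $\beta_0(b):=\overline{\E_{a\leq A}\alpha(a)D(ab)}$. By the Cauchy--Schwarz inequality,
\[
\E_{a\leq A}\alpha(a)\gamma(a)=\E_{b\leq B}|\beta_0(b)|^2\geq\epsilon^2,\qquad\text{so}\qquad\E_{a\leq A}|\gamma(a)|^2\geq\epsilon^4.
\]
Put $\epsilon_j:=\epsilon^{4\kappa(202k)^{k-1-j}}$. We claim that, for $0\leq j\leq k-1$, the function $\Delta_{\bu}\gamma_0$ is $\epsilon_j$-rational for at least $\epsilon_jA^j$ tuples $\bu\in\Z^j$.

For $j=k-1$, apply Lemma \ref{lem:CS} with the split function $F=\overline\gamma$ and with $\Psi=\gamma_0$. Each value of $(v_i^1-v_i^0)_i$ has probability at most $A^{1-k}$, and $(\epsilon^4/k)^J\geq2\epsilon^\kappa$. Hence $|\widehat{\Delta_{\bu}\gamma_0}(0)|\geq\epsilon^\kappa A$ for at least $\epsilon^\kappa A^{k-1}$ tuples. For these tuples $|\widehat{\Delta_{\bu}\gamma_0}(\xi)|\geq\epsilon^\kappa A/2$ whenever $|\xi|\leq\epsilon^\kappa/(20A)$, which gives the claim.

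Suppose that the claim holds for some $j\geq1$. The good tuples lie in $(-A,A)^j$. So at least $\epsilon_jA^{j-1}/4$ tuples in $\Z^{j-1}$ have at least $\epsilon_j^2A$ good extensions. Lemma \ref{lem:lower}, with $\epsilon_j^2$ in place of $\epsilon$, gives the claim for $j-1$.

Thus $\gamma_0$ is $\epsilon_0$-rational. By \eqref{eq:local} with $\zeta=0$, there is a progression $P_1\subset[1,A]$ with
\[
\Bigg|\sum_{a\in P_1}\sum_{b\leq B}\beta_0(b)D(ab)\Bigg|\geq\epsilon_0^{\kappa^6}AB.
\]
Proposition \ref{prop:I} gives a progression $P_2\subset[1,B]$ with $|\sum_{b\in P_2}\beta_0(b)|\geq\epsilon_0^{\kappa^8}B$, that is,
\[
\Bigg|\sum_{b\in P_2}\sum_{a\leq A}\alpha(a)D(ab)\Bigg|\geq\epsilon_0^{\kappa^8}AB.
\]
A second application, with the variables exchanged, gives $|\sum_{a\in P}\alpha(a)|\geq\epsilon_0^{\kappa^{10}}A$ for some progression $P\subset[1,A]$. All these steps are valid if $A,B\geq\epsilon_0^{-\kappa^{13}}$. Since $4\kappa^{14}(202k)^k\leq k^{2k}$ for large $k$, the proposition follows.
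\end{proof}

\section{Prime tuples along progressions}\label{sec:HL}

In this section $k$ exceeds a large absolute constant $k_0$, and $k^{10k}\leq\log N$. Put
\[
U:=N^{1/(3\kappa)},\qquad R:=U^{1/50},\qquad\Lambda_R(n):=\sum_{d\leq R}\frac{\mu(d)}{\varphi(d)}c_d(n).
\]
Since $|c_d(n)|=\varphi((d,n))$ for squarefree $d$, we have $\Lambda_R(n)\ll\tau(n)\log N$.

\begin{lemma}\label{lem:orth}
For every dual function $D$ and every $x\leq N$,
\[
\Bigg|\sum_{n\leq x}(\Lambda(n)-\Lambda_R(n))D(n)\Bigg|\leq N^{1-k^{-4k}}.
\]
\end{lemma}

\begin{proof}
We use Vaughan's identity
\[
\Lambda=\Lambda_{\leq U}+(\mu_{\leq U}*\log-\mu_{\leq U}*\Lambda_{\leq U}*1)+\mu_{>U}*(\Lambda_{>U}*1).
\]
The first term contributes $O(U)$. The second equals $\sum_{d\leq U^2}\rho_d(n)c_d(n)$, where
\[
\rho_d(n):=\sum_{\substack{b\leq U\\ d\mid b}}\frac{\mu(b)}b\log\frac nb-\sum_{\substack{b,m\leq U\\ d\mid bm}}\frac{\mu(b)\Lambda(m)}{bm}.
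\]
This coefficient is monotonic in $n$, and is $O((\log N)^2/d)$ on $[1,N]$. By Lemma \ref{lem:ram} and partial summation, the terms $d>R$ contribute $O(kN(\log N)^5R^{-1/\kappa})$. For every $d$ we have
\[
\sum_{d\mid b}\frac{\mu(b)}b=0,\qquad-\sum_{d\mid b}\frac{\mu(b)\log b}b=\frac{\mu(d)}{\varphi(d)},
\]
where $b$ runs over all positive multiples of $d$. Estimating the tails by \eqref{eq:PNT}, we get $\rho_d(n)=\mu(d)/\varphi(d)+O(U^{-1/16}\log N)$. So the terms $d\leq R$ add up to $\Lambda_R(n)+O(R^{-1}\log N)$.

The last term gives $\sum_{ab\leq x,\ a,b>U}\mu(a)\beta(b)D(ab)$, with $0\leq\beta\leq\log N$. Let $\epsilon:=N^{-k^{-3k}}$, which is at most $(\log N)^{-\kappa}$. Divide the range $U<a\leq x/U$ into $O(\epsilon^{-1}\log N)$ intervals, each contained in $[(1-\epsilon)A,A]$, where $A$ is its largest element. In each interval, replace the condition $ab\leq x$ by $b\leq B:=\lfloor x/A\rfloor$. The total error is $O(\epsilon N(\log N)^2)$.

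By \eqref{eq:PNT}, the sum of $\mu$ over any progression in $[1,A]$ is $O(AU^{-1/16})$, which is less than $\epsilon^{2k^{2k}}A$. Also $A,B\geq U/2\geq\epsilon^{-2k^{2k}}$. By Proposition \ref{prop:II}, each interval thus contributes at most $\epsilon^2N\log N$. Adding up the errors proves the lemma.
\end{proof}

Fix a prime $N<p\leq2N$, and regard functions on $[1,N]$ as functions on $\F_p$ by extending them by zero. For distinct $w_1,\dots,w_k\in\F_p$, put
\[
\mathcal L(f;g_1,\dots,g_k):=\E_{n,y\in\F_p}f(n)\prod_{i=1}^kg_i(y+w_in).
\]

\begin{lemma}\label{lem:forms}
Let $f=(\Lambda-\Lambda_R)1_{[1,x]}$ with $x\leq N$. Let $g_1,\dots,g_k$ be functions on $\F_p$ with $g_i(n)\ll\tau(n)\log N$ for $1\leq n\leq p$. Then $|\mathcal L(f;g_1,\dots,g_k)|\leq N^{-k^{-6k}}$.
\end{lemma}

\begin{proof}
First suppose that the $g_i$ are bounded. Observe that
\begin{equation}\label{eq:issplit}
n\mapsto\E_y\prod_{i=1}^kg_i(y+w_in)\quad\text{is split on }\F_p.
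\end{equation}
Indeed, put $n=z_1+\cdots+z_k$ and replace $y$ by $y-\sum_jw_jz_j$. The $i$-th factor then does not depend on $z_i$.

Let $f_0:=f/(\log N)^3$, so that $\E|f_0|^2\leq1$. Suppose that $|\mathcal L(f_0;g_1,\dots,g_k)|\geq\delta$ with $0<\delta\leq1/4$, and let
\[
G(y):=\E_nf_0(n)\prod_{i\geq2}g_i(y+(w_i-w_1)n).
\]
By the Cauchy--Schwarz inequality, $\mathcal L(f_0;\overline G,g_2,\dots,g_k)=\E|G|^2\geq\delta^2$. Define $G'$ in the same way as $G$, but with $f_01_{|f_0|\leq2/\delta^2}$ in place of $f_0$. Then $|G-G'|\leq\delta^2/2$. The function $g_1':=\delta^2\overline{G'}/2$ is split, by \eqref{eq:issplit} for the distinct coefficients $0$ and $(w_i-w_1)^{-1}$. It satisfies
\[
|\mathcal L(f_0;g_1',g_2,\dots,g_k)|\geq\delta^4/4\geq\delta^5.
\]
Repeating this for $g_2,\dots,g_k$, we find a dual function $D$ with $|\E_nf_0(n)D(n)|\geq\delta^{5^k}$. Lemma \ref{lem:orth} now shows that $|\mathcal L(f;g_1,\dots,g_k)|\leq N^{-k^{-5k}}$ for bounded $g_i$.

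In general, replace each $g_i$ by $g_i1_{|g_i|\leq M}$, where $M:=N^{k^{-5k}/(k+1)}$. The resulting form is at most $M^kN^{-k^{-5k}}=1/M$. To bound the error we use H\"older's inequality, the bound $\|g_i1_{|g_i|>M}\|_{k+1}\leq M^{-1}\|g_i\|_{2k+2}^2$, and the estimate $\sum_{n\leq p}\tau(n)^j\leq p(1+\log p)^{2^j}$. The error is at most $M^{-1}(\log N)^{O(\kappa)}$, which is acceptable.
\end{proof}

\begin{lemma}\label{lem:sing}
Let $\mathcal D=\{d_1,\dots,d_j\}$ be a set of $j\leq k$ integers in $[0,N]$. Then $\fS(\mathcal D)\leq(\log N)^{2j}$, and for $0\leq x\leq N$,
\[
\sum_{n\leq x}\prod_{i=1}^j\Lambda_R(n+d_i)=\fS(\mathcal D)x+O(NR^{-1/4}).
\]
\end{lemma}

\begin{proof}
The Euler factors of $\fS(\mathcal D)$ at primes exceeding $N$ are at most $1$, so the first assertion follows from Mertens' theorem.

Let $a(r_1,\dots,r_j)$ be the mean over $n$ of the bounded periodic function $\prod_i\mu(r_i)c_{r_i}(n+d_i)/\varphi(r_i)$. The sum in question is $x\sum_{r_i\leq R}a(r_1,\dots,r_j)+O(R^{2k})$. The function $a$ is multiplicative, and its sum over all tuples is $\fS(\mathcal D)$, because $1-c_t(n)/(t-1)=1_{t\nmid n}/(1-1/t)$ for primes $t$.

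If a prime $t$ divides exactly one $r_i$, its local factor vanishes. If it divides several, the factor has modulus at most $2/t$, and it is $O(t^{-2})$ unless $t$ divides $\Pi:=\prod_{i<i'}(d_i-d_{i'})$. Since $\omega(\Pi)\ll k^2\log N$, Rankin's trick bounds the contribution of the tuples with least common multiple exceeding $R$ by
\[
R^{-1/2}\exp\Bigg(O\Bigg(2^k+2^k\sum_{t\mid\Pi}t^{-1/2}\Bigg)\Bigg)\leq R^{-1/2}\exp\big(O(k2^k\sqrt{\log N})\big)\leq R^{-1/4}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:HL}]
Let the tuple $\bh$ have length $j\geq2$, and put $k:=\max\{j,k_0\}$. It suffices to prove the bound $N^{2-k^{-7k}}$. We may assume that $h_j<N$. For $1\leq x\leq N$ and bounded $\varsigma$, consider
\[
\sum_{q\leq(N-x)/h_j}\varsigma(q)\sum_{n\leq x}\Bigg(\prod_{i=1}^j\Lambda(n+h_iq)-\prod_{i=1}^j\Lambda_R(n+h_iq)\Bigg).
\]
This telescopes into $j$ sums, the $l$-th of which has $\Lambda-\Lambda_R$ at the argument $n':=n+h_lq$. In $\F_p$, the other arguments are $q$ and nonzero multiples of $q+(h_i-h_l)^{-1}n'$ for $i\neq l$. Absorb the ranges of $q$ and $n$ into the functions of these two variables, and add factors equal to $1$ if $j<k$. Each sum is then $p^2$ times a form covered by Lemma \ref{lem:forms}. So the whole expression is $O(kN^{2-k^{-6k}})$.

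Choose $\varsigma$ so as to produce absolute values, and sum over the multiples $x$ of $X_0:=N^{1-k^{-6k}/2}$. Rounding a general $x$ down to such a multiple changes the quantity in the definition of $\mathcal E$ by $O(X_0(\log N)^{2k})$. With Lemma \ref{lem:sing}, we obtain
\[
\sum_q\mathcal E(q,\bh)\ll N^{2-k^{-6k}/2}(\log N)^{2k}+N^2R^{-1/4},
\]
and the theorem follows.
\end{proof}

\section{Reduced residues as a martingale}\label{sec:mart}

Let $\delta_i$ be finitely many real martingale differences for a filtration $(\mathcal F_i)$, and put $V:=\sum_i\E[\delta_i^2\mid\mathcal F_{i-1}]$. For $m\geq2$, we use Rio's inequality \cite{Rio09}
\begin{equation}\label{eq:rio}
\Big\|\sum_i\delta_i\Big\|_m^2\leq(m-1)\sum_i\|\delta_i\|_m^2,
\end{equation}
and the Burkholder--Rosenthal inequality with the dependence on $m$ given by \cite{Hit90}:
\begin{equation}\label{eq:burk}
\Big\|\max_j\Big|\sum_{i\leq j}\delta_i\Big|\Big\|_m\ll m\Big(\|V\|_{m/2}^{1/2}+\big\|\max_i|\delta_i|\big\|_m\Big).
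\end{equation}

Let $\mathcal P$ be a set of primes up to $z$, and let $x$ be uniformly random modulo their product. In this section $p$ runs over $\mathcal P$. For $y\geq2$ and an integer $L\geq1$, put
\[
\xi_y(h):=\prod_{p<y}\frac{1_{p\nmid x+h}}{1-1/p},\qquad Y_y=Y_y(L):=\sum_{h=1}^L(\xi_y(h)-1).
\]
The function $\xi_y$ takes only the values $0$ and $W_y\ll\log y$. Reveal the residues $x\bmod p$ in increasing order of $p$. Then $Y_y=\sum_{p<y}X_p$ is a martingale, with differences
\[
X_p:=-\frac p{p-1}\Big(Z_p(-x)-\frac{Y_p}p\Big),\qquad Z_p(a):=\sum_{\substack{1\leq h\leq L\\ h\equiv a\Mod p}}\xi_p(h)-\frac Lp.
\]
The conditional variance of $X_p$ is
\[
V_p:=\Big(\frac p{p-1}\Big)^2\Big(Q_p-\frac{Y_p^2}{p^2}\Big),\qquad Q_p:=\frac1p\sum_{a=1}^pZ_p(a)^2.
\]

\begin{lemma}\label{lem:crude}
For $m\geq2$ we have $\|Y_y\|_m\leq\sqrt L(\log3y)^{O(m)}$. If $p\leq L$, then $\|Z_p(a)\|_m$ and $\|X_p\|_m$ are at most $\sqrt{L/p}\,(\log3p)^{O(m)}$.
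\end{lemma}

\begin{proof}
Let $\Phi(y):=\sup_L(1+\|Y_y(L)\|_m)^2/L$. Suppose that $p\leq L$. The class $a\bmod p$ contains $L_a\leq2L/p$ integers of $[1,L]$. As $p$ is invertible modulo the smaller primes, $Z_p(a)$ has the same law as $Y_p(L_a)+L_a-L/p$. Hence $\|Z_p(a)\|_m^2$ and $\|X_p\|_m^2$ are $O(\Phi(p)L/p)$.

If $L<p<y$, then $|X_p|\leq2W_y$ and $V_p\leq4W_y^2L/p$. We use \eqref{eq:rio} for the primes $p\leq L$ and \eqref{eq:burk} for the others. This gives
\[
\Phi(y)\ll m^2(\log3y)^3+m\sum_{p<y}\frac{\Phi(p)}p.
\]
By induction, $\Phi(y)\ll m^2(\log3y)^3\prod_{p<y}(1+O(m/p))$, and the lemma follows.
\end{proof}

The factor $(\log3y)^{O(m)}$ is too large for our purposes. We remove it by showing that the conditional variance is concentrated.

\begin{lemma}\label{lem:conc}
For $m\geq2$,
\[
\Big\|\sum_p(V_p-\E V_p)\Big\|_m\leq m^{O(m)}L+\sqrt L(\log3z)^{O(m)}.
\]
\end{lemma}

\begin{proof}
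By Lemma \ref{lem:crude}, $\sum_p\|Y_p^2\|_m/p^2\leq m^{O(m)}L$. For $p>L$, the relation $\xi_p^2=W_p\xi_p$ gives $Q_p-\E Q_p=(W_p-2L/p)Y_p/p$. These terms contribute at most $\sqrt L(\log3z)^{O(m)}$. It remains to treat
\[
U_P:=\sum_{P<p\leq\min\{2P,L\}}\Big(\frac p{p-1}\Big)^2(Q_p-\E Q_p)\qquad(P=1,2,4,\dots,\ P<L).
\]

We first estimate $\|U_P\|_2$. Let $\alpha,\beta,\beta_i$ run over the fractions modulo $1$ whose reduced denominator $r(\cdot)$ is squarefree and has no prime factor above $2P$. Put $G(0):=1$ and $G(\beta):=\min\{2L/P,1/\|\beta\|\}$ for $\beta\neq0$, and let
\[
B(\beta):=\sum_{\beta_1+\beta_2=\beta}\frac{G(\beta_1)G(\beta_2)}{\varphi(r(\beta_1))\varphi(r(\beta_2))}.
\]
We have $\xi_p(h)=\sum_r\mu(r)c_r(x+h)/\varphi(r)$, where $r$ runs over the products of primes of $\mathcal P$ below $p$. For $1\leq a\leq p$, the coefficient of $e(\alpha x)$ in $Z_p(a)$ is therefore $e(\alpha a)$ times a number which depends on $a$ only through $L_a$, and which has modulus at most $G(p\alpha)/\varphi(r(\alpha))$. It vanishes if $p\mid r(\alpha)$. Also, $L_a$ is constant on each of two intervals that partition $[1,p]$. Squaring and averaging over $a$, we obtain
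\[
\operatorname{Var}Q_p\leq\sum_{\substack{\alpha\neq0\\ p\nmid r(\alpha)}}B(p\alpha)^2\min\{1,(p\|\alpha\|)^{-2}\}.
\]

Now sum over $p$ with $\beta=p\alpha=b/r$ fixed, where $0<|b|\leq r/2$. Write $\alpha=b'/r$ with $0<|b'|\leq r/2$. Then $pb'=b+jr$ for some integer $j$, and $p\|\alpha\|\geq|j|/2$. Since $0<|b+jr|\leq Pr\leq(2P)^{\omega(r)+1}$, each $j$ arises from $O(1+\omega(r))$ primes $p\in(P,2P]$. Hence
\[
\sum_p\operatorname{Var}Q_p\ll\sum_\beta2^{\omega(r(\beta))}B(\beta)^2\leq\sum_{\beta_1+\cdots+\beta_4=0}\prod_{i=1}^4\frac{2^{\omega(r(\beta_i))}G(\beta_i)}{\varphi(r(\beta_i))}.
\]
Fix the denominators $r_i=r(\beta_i)$. There are no solutions unless each prime factor of $[r_1,\dots,r_4]$ divides two of them. In that case the fundamental lemma of Montgomery and Vaughan \cite{MV86} gives
\[
\sum_{\substack{\beta_1+\cdots+\beta_4=0\\ r(\beta_i)=r_i}}\prod_iG(\beta_i)\leq\frac1{[r_1,\dots,r_4]}\prod_i\Bigg(r_i\sum_{r(\beta)=r_i}G(\beta)^2\Bigg)^{1/2}\ll\frac{r_1r_2r_3r_4}{[r_1,\dots,r_4]}\Big(\frac LP\Big)^2.
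\]
The sum over the $r_i$ is at most a product of factors $1+5^4/t$ over the primes $t\leq2P$. Thus $\sum_p\operatorname{Var}Q_p\leq(L/P)^2(\log3P)^{O(1)}$, and so $\|U_P\|_2\leq LP^{-1/2}(\log3P)^{O(1)}$.

On the other hand, Lemma \ref{lem:crude} gives $\|U_P\|_{2m}\leq L(\log3P)^{O(m)}$. Since $\E|U_P|^m\leq\|U_P\|_2\|U_P\|_{2m}^{m-1}$, we get
\[
\|U_P\|_m\leq LP^{-1/(2m)}(\log3P)^{O(m)}.
\]
The sum of this bound over the powers of two $P$ is at most $m^{O(m)}L$.
\end{proof}

We also need a martingale central limit theorem for moments.

\begin{lemma}\label{lem:clt}
Let $K\geq2$, $S:=\sum_i\delta_i$ and $\Theta:=\sum_i\sum_{j=3}^{2K}\E[|\delta_i|^j\mid\mathcal F_{i-1}]$. If $\|V\|_K\leq2$, then
\[
|\E S^K-\mu_K|\leq K^{O(K)}(1+\|\Theta\|_2)^{1/2}\big(\|V-1\|_2+\|\Theta\|_2\big).
\]
\end{lemma}

\begin{proof}
Let $u(s,v):=\sum_j\binom K{2j}\mu_{2j}s^{K-2j}v^j$. Then $u(0,1)=\mu_K$ and $u(s,0)=s^K$. Moreover $u(s,v+\sigma^2)=\E u(s+\sigma\mathcal G,v)$ for a standard Gaussian $\mathcal G$ and all real $v$.

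Let $S_i$ be the partial sums of $S$. Put $\sigma_i^2:=\E[\delta_i^2\mid\mathcal F_{i-1}]$ and $v_i:=1-\sum_{l\leq i}\sigma_l^2$, so that $v_i$ is $\mathcal F_{i-1}$-measurable. By Taylor's formula,
\[
\E[u(S_i,v_i)\mid\mathcal F_{i-1}]-u(S_{i-1},v_{i-1})=\sum_{j=3}^K\frac{\partial_s^ju(S_{i-1},v_i)}{j!}\big(\E[\delta_i^j\mid\mathcal F_{i-1}]-\mu_j\sigma_i^j\big).
\]
Let $\Xi:=1+\max_i|S_i|+\sqrt V$. Since $\sigma_i^j\leq\E[|\delta_i|^j\mid\mathcal F_{i-1}]$, the sum of the right side over $i$ has modulus at most $K^{O(K)}\Xi^K\Theta$. Also $|u(S,1-V)-S^K|\leq K^{O(K)}\Xi^K|V-1|$. Finally, \eqref{eq:burk} with $m=2K$ gives $\|\Xi^K\|_2\leq K^{O(K)}(1+\E\Theta)^{1/2}$. The lemma follows by the Cauchy--Schwarz inequality.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

We take $C$ to be large, and none of the implied constants below depend on it. For $q$ in the range of the theorem, put
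\[
H:=\frac Nq,\qquad\varrho:=\frac{\varphi(q)}q,\qquad z:=(H\log N)^{8K}.
\]
Then $\varrho\gg1/\log_2N$ and $H=\lambda\varrho\log N\gg\log N/\log_2N$. Hence $z\leq H^{24K}\leq N^{24K\eta}\leq N^{1/20}$.

Call $q$ \emph{good} if $\mathcal E(q,\bh)\leq N/z$ for all tuples $\bh$ of length at most $K$. For tuples of length one this holds by \eqref{eq:PNT}. At most $KN^{K\eta}$ tuples are relevant. By Theorem \ref{thm:HL} and Markov's inequality, the number of $q$ which are not good is at most
\[
KN^{25K\eta}N^{1-K^{-C_0K}}\leq N^{1-2\eta}.
\]
Here we used that $K\leq N^\eta$ whenever the range of $q$ is nonempty. From now on $q$ is good.

We compare the primes with a random model. In Section \ref{sec:mart}, take for $\mathcal P$ the set of primes $p\leq z$ with $p\nmid q$, and write $\xi:=\xi_{2z}$ and $W:=W_{2z}$. Let $\ell(n):=\log\max\{n,\sqrt N\}$. Since $W/\varrho\ll\log z\leq24K\eta\log N$, we have $W\leq\varrho\ell(n)$. Given $x$, let the variables $\Lambda^*(n)$ for $n\leq N$ be independent, with $\Lambda^*(n)=\ell(n)$ with probability $\xi(n)/(\varrho\ell(n))$ and $\Lambda^*(n)=0$ otherwise. If $0=h_1<\cdots<h_k<H$ and $k\leq K$, then
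\begin{equation}\label{eq:modelcorr}
\E\prod_{i=1}^k\Lambda^*(n+h_iq)=\varrho^{-k}\prod_{p\in\mathcal P}\frac{1-|\bh\bmod p|/p}{(1-1/p)^k}=\varrho^{-1}\fS(q\bh)\big(1+O(k^2/z)\big).
\end{equation}

Expand the $K$-th power in $\sum_a^*(\sum_{n\equiv a}(\Lambda(n)-1/\varrho))^K$, and group the terms according to the differences between the variables. We obtain at most $(5H)^K$ sums
\[
\pm\varrho^{-j}\sum_{\substack{n\in I\\ (n,q)=1}}\prod_{i=1}^k\Lambda(n+h_iq)^{m_i},\qquad m_i\geq1,\quad j+\sum_im_i=K,
\]
where $0=h_1<\cdots<h_k$ and $I\subset[1,N-h_kq]$ is an interval. The same expansion holds for $\Lambda^*$, and the sums with $k=0$ agree.

For $k\geq1$, let $w(n):=\prod_i\ell(n+h_iq)^{m_i-1}$, which is nondecreasing. For all but $O(K\sqrt N)$ values of $n$, we may replace the summand by $w(n)\prod_i\Lambda(n+h_iq)$ and drop the condition $(n,q)=1$. Since $q$ is good, partial summation shows that the sum over $n$ is
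\[
\fS(q\bh)\sum_{n\in I}w(n)+O((\log N)^{4K}N/z).
\]
The expectation of the corresponding sum for $\Lambda^*$ satisfies the same estimate. This follows from \eqref{eq:modelcorr}, the bound $\fS(q\bh)\leq(\log N)^{2K}$, and the fact that $\varrho y+O(\tau(q))$ integers up to $y$ are coprime to $q$. The total error, divided by $\varphi(q)$, is $\ll(H\log N)^{7K}/z$. Therefore
\begin{equation}\label{eq:transfer}
M_K(N;q)=\frac1{\varphi(q)}\sideset{}{^*}\sum_{a\Mod q}\E S_a^K+O\Big(\frac1{\log N}\Big),
\end{equation}
where
\[
S_a:=\frac1s\sum_{\substack{n\leq N\\ n\equiv a\Mod q}}(\varrho\Lambda^*(n)-1),\qquad s^2:=\varrho H\log q.
\]

Fix $a$, and let $n$ run over the $L=H+O(1)$ terms of this sum. As $q$ is invertible modulo each $p\in\mathcal P$, the numbers $\xi(n)$ have the same joint law as $\xi(1),\dots,\xi(L)$. Reveal first the residues of $x$, and then the values $\Lambda^*(n)$. This makes $S_a$ a martingale, with differences $X_p/s$ followed by $(\varrho\Lambda^*(n)-\xi(n))/s$. Its conditional variance $V$ is given by
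\[
s^2V=\sum_pV_p+\sum_n\xi(n)(\varrho\ell(n)-W).
\]
Apply Lemma \ref{lem:conc} to the first sum, and Lemma \ref{lem:crude} with partial summation to the second. Since $(\log z)^{O(K)}\leq K^{O(K)}H^{1/10}$, we get
\begin{equation}\label{eq:Vconc}
\|V-\E V\|_K\leq K^{O(K)}\Big(\frac1{\varrho\log N}+H^{-2/5}\Big).
\end{equation}
Note that $H^{-2/5}\ll\lambda^{-1/2}$ if $H\leq(\log N)^3$, and $H^{-2/5}\leq1/\log N$ otherwise.

To compute $\E V=\E S_a^2$, we use the estimate
\[
2\varrho\sum_{m\leq L}(L-m)\fS(\{0,mq\})=L^2-\varrho L\log L+O(\varrho L(\log_2q)^3)
\]
of Friedlander and Goldston \cite[Proposition 3]{FG96}, in the form used in \cite[proof of Lemma 2.2]{Leu}. We also have $\sum_n\ell(n)=L\log N+O(L+\log N)$. With \eqref{eq:modelcorr}, these give
\[
s^2\E V=\varrho L\log(N/L)+O(\varrho L(\log_2N)^3+\varrho\log N),
\]
and hence
\begin{equation}\label{eq:Vmean}
\E V=1+O\Big(\frac{(\log_2N)^3}{\log N}\Big).
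\end{equation}
In particular $\|V\|_K\leq2$, because $K^{CK}\leq\log N$.

It remains to bound $\Theta$. For $p\leq L$, Lemma \ref{lem:crude} gives $\|X_p/s\|_{4K}\leq\vartheta p^{-2/5}$, where $\vartheta=K^{O(K)}(\varrho\log N)^{-1/2}\leq1$. These differences contribute $O(K\vartheta^3)$ to $\|\Theta\|_2$. Every other difference has modulus at most $2\varrho(\log N)/s\leq3\lambda^{-1/2}$. As $\lambda\geq1$, together they contribute at most $2K9^K\lambda^{-1/2}V$ to $\Theta$. Thus
\begin{equation}\label{eq:Theta}
\|\Theta\|_2\leq K^{O(K)}\Big(\lambda^{-1/2}+\frac1{\log N}\Big).
\end{equation}
The theorem follows from Lemma \ref{lem:clt} and \eqref{eq:transfer}--\eqref{eq:Theta}. \qed

\begin{remark}
Suppose, as in \cite{Leu}, that $\mathcal E(q,\bh)\ll_kN^{1-\delta}$. For fixed $K$ and large $N$, every modulus $q\geq N^{1-c\delta/K}$ with $\varphi(q)\leq N/\log N$ is then good, where $c>0$ is a small absolute constant. The proof gives the error term of Theorem \ref{thm:main} for all such $q$.
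\end{remark}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Choose $c$ so that $K^{CK}\leq(\log N)^{\epsilon/4}$ throughout the stated range of $K$. The first assertion follows by taking the union of the exceptional sets in Theorem \ref{thm:main}. The case $K=1$ is a consequence of \eqref{eq:PNT}.

Let $K$ be the largest even integer in the range, and let $\chi(t)$ be the characteristic function of the variable whose moments are $M_j(N;q)$. Since $\mu_K/K!\leq(e/K)^{K/2}$, Taylor's formula gives
\[
\chi(t)-e^{-t^2/2}\ll|t|e^{|t|}(\log N)^{-\epsilon/4}+(et^2/K)^{K/2}.
\]
Esseen's smoothing inequality on $|t|\leq\sqrt K/3$ shows that the distribution function differs from the Gaussian one by $O(K^{-1/2})$. Centring at $N/\varphi(q)$ instead changes the variable by only $O((\log N)^{-1/2})$.
\end{proof}

\section{Proof of Theorem \ref{thm:fail}}

Let $C_1\geq1$ be an absolute constant, to be chosen shortly, and put
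\[
z:=(C_1\log H)^2,\qquad u:=\frac{\log H}{\log z}.
\]
For large $N$ we have $u\geq\log_2N$. Let $P$ be the product of the primes in $(z/2,z]$ that do not divide $q$. Then $P\leq e^z=N^{o(1)}$. Since $\omega(q)=o(z/\log z)$, we also have $\omega(P)\geq z/(3\log z)$.

We need an irregularity of the sieve at the prescribed length $H$.

\begin{lemma}\label{lem:osc}
If $C_1$ is large enough, there is a divisor $P'$ of $P$ such that
\[
\Bigg|\,|\{1\leq h\leq H:(h,P')=1\}|-\frac{\varphi(P')}{P'}H\Bigg|\geq\sqrt He^{3u}.
\]
\end{lemma}

\begin{proof}
Consider the polynomial
\[
F(w):=\sum_{d\mid P}(-w)^{\omega(d)}\{H/d\},
\]
where $\{\cdot\}$ is the fractional part. For $N$ large in terms of $C_1$, the implied constants below do not depend on $C_1$.

Define $\sigma\in(0,1)$ by $z^{1-\sigma}=\log H$. Since $\{y\}\leq y^\sigma$, for $|w|\leq2$ we have
\[
|F(w)|\leq H^\sigma\prod_{p\mid P}(1+2p^{-\sigma})\leq H(\log H)^{-u}e^{O(u)}.
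\]
Next let $j:=\lfloor\log H/\log(z/2)\rfloor+1=u+O(u/\log z+1)$. Every $d\mid P$ with $j$ prime factors lies in $(H,z^j]$. All terms of $F(-1)$ are nonnegative, so
\[
F(-1)\geq H\binom{\omega(P)}jz^{-j}\geq H(3j\log z)^{-j}\geq H(\log H)^{-u}e^{-O(u)}.
\]

Let $\vartheta>0$ be the harmonic measure of the slit $[0,1]$, seen from $-1$, in the domain $\{|w|<2\}\setminus[0,1]$. By the two-constants theorem,
\[
|F(-1)|\leq\Big(\max_{[0,1]}|F|\Big)^\vartheta\Big(\max_{|w|=2}|F|\Big)^{1-\vartheta}.
\]
Hence $|F(w)|\geq H(C_2\log H)^{-u}$ for some $w\in[0,1]$ and some absolute constant $C_2\geq1$. We take $C_1:=e^3C_2$. As $\sqrt H=(C_1\log H)^u$, this says that $|F(w)|\geq\sqrt He^{3u}$.

Form a random divisor $P'$ of $P$ by keeping each prime independently with probability $w$. Then $F(w)$ is the expectation of
\[
\sum_{d\mid P'}\mu(d)\{H/d\}=\frac{\varphi(P')}{P'}H-|\{1\leq h\leq H:(h,P')=1\}|,
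\]
and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fail}]
We use Maier's matrix method. Let $P'$ be as in Lemma \ref{lem:osc}, so that necessarily $P'>1$. Let
\[
\mathcal A:=\{1\leq a\leq q:(a,q)=1,\ P'\mid a\},\qquad|\mathcal A|=\frac{\varphi(q)}{P'}+O(\tau(q)).
\]
For each $h$, apply \eqref{eq:PNT} to the class $hq\bmod P'$ in the interval $(hq,(h+1)q]$. This gives
\[
\sum_{a\in\mathcal A}\sum_{0\leq h\leq H}\Lambda(a+hq)=\frac q{\varphi(P')}|\{1\leq h\leq H:(h,P')=1\}|+O(HN^{15/16}).
\]
The inner sum is $\psi(N;q,a)+O(\log N)$, and both $H$ and $P'$ are $N^{o(1)}$. Hence
\[
\E_{a\in\mathcal A}\sum_{\substack{n\leq N\\ n\equiv a\Mod q}}\Big(\Lambda(n)-\frac q{\varphi(q)}\Big)=\frac q{\varphi(q)}\Bigg(\frac{P'}{\varphi(P')}\sum_{\substack{1\leq h\leq H\\ (h,P')=1}}1-H\Bigg)+O(\log N).
\]
After division by $\sqrt{N\log q/\varphi(q)}$, this has modulus at least $e^{3u}/(2\sqrt{\log N})\geq e^{2u}$. For even $K$, Jensen's inequality gives
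\[
M_K(N;q)\geq\frac{|\mathcal A|}{\varphi(q)}e^{2uK}\geq e^{2uK-z-1}.
\]
This is at least $e^{uK}\geq(\log N)^K$ as soon as $K\geq(z+1)/u$. Since $(z+1)/u\ll\log H\log_2H$, the theorem follows.
\end{proof}

\section{Future work}

A factor $(\log_3N)^3$ separates Corollary \ref{cor:main} from Theorem \ref{thm:fail}. Our approach cannot close this gap entirely, because Lemma \ref{lem:CS} gives no saving once $2^k$ is much larger than $\log N$. Moreover, our optimality statement concerns the range of $K$ that is valid for all sizes of $q$ at once. When $N/q$ is much larger than a power of $\log N$, it would be interesting to know whether the moments stay Gaussian up to order $(\log(N/q))^{1+o(1)}$. Finally, we do not know how to remove the exceptional moduli from Theorem \ref{thm:main}, or how to replace $\eta=K^{-CK}$ by $c/K$, without a prime $k$-tuple conjecture.

\end{document}
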